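\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T^2}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\intx}{\int_0^T\!\!\int_\Omega}
\newcommand{\inty}{\int_0^T\!\!\int_{\TT}}

\begin{document}
\title[Global Euler limit with inflow and outflow]{Global-in-time compressible Euler limit for the 3-d Boltzmann equation with inflow and outflow}
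\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hard-sphere Boltzmann equation in a three-dimensional slab through which the gas flows. The incoming distributions on the two faces are small, smooth, decaying perturbations of a uniform stream whose normal Mach number differs from $0$ and $\pm1$. They have no symmetry and do not depend on the Knudsen number $\eps$. We prove global existence and decay with bounds independent of $\eps$. We then show that the solutions converge, uniformly for $0\le t<\infty$ and at the sharp rate $\sqrt\eps$, to a global classical solution of the full compressible Euler equations, with the nonlinear boundary conditions determined by the Knudsen layer problem.\\
{\bf Keywords}: Boltzmann equation; compressible Euler limit; incoming boundary condition; Knudsen layer; global well-posedness\\
{\bf AMS classification code}: 35Q20; 35Q31; 76P05
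\end{abstract}
\maketitle

\section{Introduction}

A gas of hard spheres with Knudsen number $\eps\in(0,1]$ is described by the Boltzmann equation
\begin{align}\label{B}
\cT F:=\partial_tF+v\cdot\nabla_xF=\frac1\eps Q(F,F).
\end{align}
Here $F(t,x,v)$ is the density of particles with velocity $v\in\R^3$ at the point $x=(y,z)\in\Omega:=\TT\times(0,1)$. The collision operator $Q=Q^+-Q^-$ is given by
\begin{gather*}
Q^+(f,g)=\frac12\iint_{\R^3\times S^2}|(v-v_*)\cdot\vartheta|\,\big(f(v')g(v_*')+g(v')f(v_*')\big)\dif\vartheta\dif v_*,\\
Q^-(f,g)=\frac12\big(f\nu[g]+g\nu[f]\big),\qquad
\nu[g]=\iint_{\R^3\times S^2}|(v-v_*)\cdot\vartheta|\,g(v_*)\dif\vartheta\dif v_*,
\end{gather*}
where $v'=v-((v-v_*)\cdot\vartheta)\vartheta$ and $v_*'=v+v_*-v'$.

Let $\mu$ be a Maxwellian with constant density, velocity $\bar u$ and temperature $\bar\theta$. The gas starts in this uniform motion and is disturbed through the faces of the slab:
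\begin{align}\label{data}
F=\mu\quad\text{for }t\le0,\qquad F=\mu+b(t,y,v)\quad\text{on }\Sigma_-,
\end{align}
where $\Sigma_-=\{z=0,\,v_3>0\}\cup\{z=1,\,v_3<0\}$.

Put $\psi=(1,v,|v|^2)$, $v_0=1$ and $\partial_0=\partial_t$. The Maxwellians near $\mu$ are $M[w]=\mu e^{w\cdot\psi}$ with small $w\in\R^5$. In these variables the full compressible Euler equations of a monatomic gas read
\begin{align}\label{E}
\sum_{i=0}^3\partial_i\cF_i(w)=0,\qquad \cF_i(w)=\int v_i\psi M[w]\dif v.
\end{align}
The matrices $A_i(w)=\cF_i'(w)=\int v_i\,\psi\otimes\psi\,M[w]\dif v$ are symmetric, and $A_0$ is positive definite. The eigenvalues of $A_0(0)^{-1}A_3(0)$ are $\bar u_3$ and $\bar u_3\pm(5\bar\theta/3)^{1/2}$.

For a Maxwellian $N$ let
\[
\langle f,g\rangle_N=\int\frac{fg}N\dif v,\qquad \|g\|_N^2=\langle g,g\rangle_N,\qquad \|g\|_{N,\pm}=\|\jv^{\pm1/2}g\|_N,
\]
with $\jv=(1+|v|^2)^{1/2}$. We fix a Maxwellian $m=\mu e^{-a|v|^2}$, slightly colder than $\mu$. When $N=m$ we omit the index and call the corresponding spaces $\cH$ and $\cH_\pm$.

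In general $\mu+b$ is not the trace of an Euler solution, and a Knudsen layer of width $\eps$ forms at each face. Its amplitude does not tend to zero with $\eps$. According to the formal theory \cite{So,BGS}, this layer selects the boundary conditions for \eqref{E}. For $b_0\in\cH_+$, let $\mathcal C_\pm(b_0)$ be the set of $W\in\R^5$, $|W|\le a$, for which there is a function $H(\xi,v)$, $\xi\ge0$, with
\begin{align}\label{layer}
\begin{cases}
\pm v_3\partial_\xi H=Q(H,H),\qquad H(0,v)=\mu+b_0\quad\text{for }\pm v_3>0,\\[2pt]
\sup_\xi\|H-\mu\|_+\le a,\qquad \int_0^\infty\|H-M[W]\|_+^2\dif\xi<\infty.
\end{cases}
\end{align}
The expected initial and boundary conditions are
\begin{align}\label{EBC}
w|_{t=0}=0,\qquad w(t,y,0)\in\mathcal C_+(b(t,y)),\qquad w(t,y,1)\in\mathcal C_-(b(t,y)).
\end{align}

Without boundaries, the limit from \eqref{B} to \eqref{E} was proved by Nishida \cite{Ni}, Caflisch \cite{Ca}, and Ukai and Asano \cite{UA}; see also \cite{GJJ}. These results hold on a finite time interval, and in general smooth Euler flows do break down \cite{Si}. Limits with shocks, or for arbitrarily long times, are known for planar wave patterns; see \cite{Yu,XZ,HWWY} and the recent work of Choe, Kang and Kim \cite{CKK}. Guo and Jang \cite{GJ} constructed a global Hilbert expansion for the Vlasov--Poisson--Boltzmann system, where the electric field prevents shocks in small irrotational flows.

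For impermeable walls, the limit was justified by Guo, Huang and Wang \cite{GHW} and by Jiang, Luo and Tang \cite{JLT}. There the time interval is finite and the layers vanish with $\eps$. For a boundary crossed by the gas, the layer problem \eqref{layer} itself is well understood near equilibrium, by work of Coron, Golse and Sulem \cite{CGS}, Ukai, Yang and Yu \cite{UYY}, Liu and Yu \cite{LY}, and Jiang, Luo, Wu and Yang \cite{JLWY}. It imposes one condition for each incoming characteristic of \eqref{E}. For fixed $\eps$, global solutions with incoming data go back to Guo \cite{Gu}. We are not aware of an earlier derivation of \eqref{E}, \eqref{EBC} from \eqref{B} for three-dimensional flows on the whole time axis. We give such a derivation under the following hypotheses, where $Z=(\partial_t,\partial_{y_1},\partial_{y_2})$.

\begin{assumption}\label{ass}
\mbox{}\\
(1) $\bar u_3\ne0$ and $\bar u_3^2\ne5\bar\theta/3$, that is, $A_3(0)$ is invertible.\\[0.3em]
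(2) $J\ge3$ is an integer, $\ell=5J+9$ and $s=2\ell$. We have $b=0$ for $t\le0$, $\mu+b\ge0$, and
\[
\delta^2:=\sum_{|\alpha|\le s+2}\int_\R\int_{\TT}(1+|t|)^J\|Z^\alpha b\|_+^2\dif y\dif t<\infty .
\]
\end{assumption}

By (1) and the inverse function theorem, every $F$ close to $\mu$ in $\cH$ has a unique decomposition with small $w$,
\begin{align}\label{dec}
F=M+G,\qquad M=M[w],\qquad \int v_3\psi\,G\dif v=0.
\end{align}
Thus $M$ has the same \emph{normal fluxes} of mass, momentum and energy as $F$. The energy and dissipation functionals are
\[
E_n(t)=\sum_{|\alpha|\le n}\int_\Omega\big(|Z^\alpha w|^2+\|Z^\alpha G\|^2\big)\dif x,\qquad
D_n(t)=\frac1\eps\sum_{|\alpha|\le n}\int_\Omega\|Z^\alpha G\|_{M,+}^2\dif x .
\]

The first theorem gives global solutions under a smallness condition that does not involve $\eps$.

\begin{theorem}\label{th1}
There are $a,\delta_0,C>0$, depending only on $\mu$ and $J$, with the following property. Let Assumption \ref{ass} hold with $\delta\le\delta_0$. Then, for every $\eps\in(0,1]$, problem \eqref{B}--\eqref{data} has a unique global solution $F^\eps=M[w^\eps]+G^\eps$ with $\|\sup_{t,x}|F^\eps-\mu|\,\|_+\le a$. It is nonnegative and satisfies
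\begin{gather}
\sup_{t\ge0}E_s(t)+\int_0^\infty D_s(t)\dif t\le C\delta^2,\label{main1}\\
\sum_{|\gamma|\le\ell+1}\|Z^\gamma(F^\eps-\mu)(t,x)\|_++|\nabla_{t,x}w^\eps(t,x)|\le C\delta(1+t)^{-J/2}.\label{main2}
\end{gather}
\end{theorem}

The second theorem is the hydrodynamic limit.

\begin{theorem}\label{th2}
Under the hypotheses of Theorem \ref{th1}, problem \eqref{E}, \eqref{EBC} has a global classical solution $w$, whose derivatives of order $0,\dots,\ell+1$ are bounded by $C\delta(1+t)^{-J/2}$. On every interval $[0,T]$ it is the only Lipschitz solution with $|w|\le a$. For all $\eps\in(0,1]$,
\begin{align}\label{rate}
\sup_{t\ge0}\int_\Omega\|F^\eps-M[w]\|_+^2\dif x\le C\delta^2\eps .
\end{align}
The rate is sharp. Suppose that, for some $t$ and all $y$ in a set of positive measure, $\mu+b(t,y)$ does not agree on $\{v_3>0\}$ with a Maxwellian. Then, at that time,
\[
\liminf_{\eps\to0}\frac1\eps\int_\Omega\|F^\eps-M[w]\|_+^2\dif x>0 .
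\]
\end{theorem}

The limit flows may have vorticity and variable entropy. Indeed, let $\tilde w$ be any sufficiently small smooth solution of \eqref{E} for $t\le T$ that vanishes for $t\le0$. If $b$ is the trace of $M[\tilde w]-\mu$, suitably continued beyond $T$, then $w=\tilde w$ on $[0,T]$ by uniqueness. The flat geometry and the uniform initial state are used in the proof. We do not treat curved boundaries or initial layers.

There are two difficulties. First, the density, velocity and temperature of $F$ vary by $O(\delta)$ across the layer, so the usual local Maxwellian is not a good weight for energy estimates. The normal fluxes have no layer, by the conservation laws. Hence the Maxwellian in \eqref{dec} is Lipschitz uniformly in $\eps$, while the linearized collision operator remains coercive on $G$. Second, no interior dissipation survives in the limit, and in a subsonic stream some sound rays run parallel to the faces forever. We control the fluid part by the dissipation at the faces, with a loss of five derivatives. This gives algebraic decay, which is enough to close the estimates. No asymptotic expansion is used.

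Several ingredients come from earlier work. The splitting \eqref{dec} and the use of two Maxwellian weights modify the method of Liu, Yang and Yu \cite{LYY}. Constancy of the fluxes is a standard tool for half-space problems \cite{BCN,CGS}, and another splitting adapted to the boundary was proposed for numerical purposes in \cite{LM}. Estimating tangential derivatives and recovering normal ones from the equations is classical \cite{MN}; see \cite{HR} for a version that is uniform in a relaxation time. Small non-characteristic layers were absorbed by the dissipation in the viscous setting in \cite{GG}. Combining bounded high norms with decaying low norms follows Guo and Tice \cite{GT}. For algebraic decay of linear waves damped at the boundary of a waveguide, see \cite{Wa}.

Section 2 contains the local theory for fixed $\eps$. The uniform a priori estimates are derived in Section 3, and the two theorems are proved in Section 4.

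We use the following conventions. The letter $C_0$ denotes constants that depend only on $\mu$ and $J$, and not on $a$. The number $a$ is fixed so small that the finitely many terms with a factor $C_0a$ below can be absorbed. The constants $c$ and $C$ may also depend on $a$, but never on $\eps$, $T$, $\delta$ or the parameter $\eta$ of Section 3.

\section{Local well-posedness}

We first recall some properties of $Q$; see \cite{GPS} and \cite[Chapter 7]{CIP}. They hold uniformly for $N=M[w']$ with $w'$ in a fixed small ball, which we take to include $m$. We have
\begin{align}\label{Q}
\|Q^\pm(f,g)\|_{N,-}\le C_0\|f\|_{N,+}\|g\|_{N,+},\qquad\int\psi\,Q(f,g)\dif v=0 .
\end{align}
The operator $L_N=-2Q(N,\cdot)$ is symmetric for $\langle\cdot,\cdot\rangle_N$, with kernel $\{N\psi\cdot\kappa:\kappa\in\R^5\}$. If $P_N$ is the orthogonal projection onto the kernel, then $\langle L_Ng,g\rangle_N\ge C_0^{-1}\|g-P_Ng\|_{N,+}^2$. Finally,
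\[
L_m=\nu-K,\qquad K=K^+-K^-,\qquad K^+g=2Q^+(m,g),\qquad K^-g=m\nu[g],
\]
where $\nu=\nu[m]$ satisfies $C_0^{-1}\jv\le\nu\le C_0\jv$, and $K^\pm$ are compact on $\cH$ and preserve positivity.

Suppose that $\int v_3\psi g\dif v=0$, and write $P_Ng=N\psi\cdot\kappa$. Then $A_3(w')\kappa=-\int v_3\psi(g-P_Ng)\dif v$, so $|\kappa|\le C_0\|g-P_Ng\|_N$. Hence there is $c_0>0$, independent of $a$, such that
\begin{align}\label{coer}
\langle L_Ng,g\rangle_N\ge c_0\|g\|_{N,+}^2\qquad\text{if }\int v_3\psi g\dif v=0.
\end{align}
For $|w|\le a$ we have $\|M[w]-m\|_+\le C_0a$. By \eqref{Q} and \eqref{coer} with $N=m$, the same $g$ therefore satisfy
\begin{align}\label{coer2}
\langle L_{M[w]}g,g\rangle\ge\frac{c_0}2\|g\|_+^2 .
\end{align}

The perturbation $f=F-\mu$ solves
\begin{align}\label{f}
\eps\cT f+\nu f=Kf+2Q(\mu-m,f)+Q(f,f),\qquad f|_{\Sigma_-}=b .
\end{align}
Let $\cX_T$ be the space of functions on $(-\infty,T]\times\Omega\times\R^3$ that vanish for $t\le0$ and have finite norm $\|f\|_{\cX_T}=\|\sup_{t\le T,\,x}|f|\,\|_+$. Solutions are understood along characteristics.

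\begin{theorem}\label{loc}
Let Assumption \ref{ass} hold with $\delta$ small. There is $\tau>0$ such that every solution of \eqref{f} with $T\ge0$ and $\|f\|_{\cX_T}\le a/4$ extends to a solution with $\|f\|_{\cX_{T+\tau\eps}}\le a$. A solution with $\|f\|_{\cX_T}\le a$ is unique in this class, and it satisfies $\mu+f\ge0$ and $Z^\alpha f\in\cX_T$ for $|\alpha|\le s$.
\end{theorem}

\begin{proof}
Sobolev's inequality in $(t,y)$, applied for each $v$, gives
\begin{align}\label{bsup}
\big\|\sup_{t\ge0,\,y}(1+t)^{J/2}|Z^\alpha b|\,\big\|_+\le C\delta,\qquad|\alpha|\le s .
\end{align}

Step 1: Existence. Let a bar denote the supremum of the modulus over $[T,T+\tau\eps]\times\Omega$. Suppose that $\eps\cT g+\nu g=g_1+g_2$ there, with initial and incoming values bounded by $g_0(v)$. Integration along characteristics gives $\bar g\le g_0+\min(\tau,\nu^{-1})\bar g_1+\nu^{-1}\bar g_2$. Thus
\begin{align}\label{char}
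\|\bar g\|_+\le\|g_0\|_++C_0\sqrt\tau\,\|\bar g_1\|+C_0\|\bar g_2\|_- .
\end{align}
We apply this with $g_1=Kf$ and $g_2=2Q(\mu-m,f)+Q(f,f)$. Since $K^\pm$ and $Q^\pm$ preserve positivity, suprema can be moved inside them. On the ball $\|\bar f\|_+\le3a/4$ the resulting map has Lipschitz constant at most $C\sqrt\tau+C_0a\le1/2$. The data contribute at most $a/4+C\delta\le3a/8$. The contraction principle gives the extension.

Step 2: Uniqueness and regularity. Let $g\in\cX_T$ solve
\[
\eps\cT g+\nu g=Kg+Q(k,g)+g_3,\qquad \|\sup|k|\,\|_+\le C_0a.
\]
Using \eqref{char} on successive intervals, we get
\[
\|g\|_{\cX_T}\le C_{T,\eps}\big(\|\sup\nolimits_{\Sigma_-}|g|\,\|_++\|\sup|g_3|\,\|_-\big).
\]
For the difference of two solutions this gives uniqueness. It also applies to backward difference quotients in $(t,y)$ of $Z^\beta f$, because in their equation the highest order term is multiplied only by $\mu-m$, $f$ or a translate of $f$. Induction on $|\beta|$ and \eqref{bsup} give $Z^\alpha f\in\cX_T$ for $|\alpha|\le s$.

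Step 3: Positivity. We have $\nu[F]\ge\nu-C_0a\jv\ge\nu/2$. Hence $F_-=\max(-F,0)\le|f|$ has zero data and satisfies
\[
\eps\cT F_-+\tfrac12\nu F_-\le2Q^+(|F|,F_-)\le K^+F_-+2Q^+(|F-m|,F_-).
\]
The argument for \eqref{char} applies to this inequality and yields $F_-=0$.
\end{proof}

By \eqref{f}, for almost every $v$ the functions $Z^\alpha f$ and $\cT Z^\alpha f$, $|\alpha|\le s$, are bounded, with majorants in $\cH_+$ and $\cH_-$ respectively. So $Z^\alpha f$ has traces on the planes $z=\mathrm{const}$, and Green's formula holds. This justifies the energy identities below and shows that all quantities in them are finite. For $|\alpha|<s$ and almost every $v$, the function $Z^\alpha f$ is Lipschitz in $(t,x)$. By dominated convergence it is continuous up to the boundary with values in $\cH_+$.

\section{A priori estimates}

We use the pointwise quantities
\[
[w]_n=\sum_{|\alpha|\le n}|Z^\alpha w|,\qquad [G]_{n,N}=\sum_{|\alpha|\le n}\|Z^\alpha G\|_{N,+},\qquad e_n=[w]_n+\sum_{|\alpha|\le n}\|Z^\alpha G\|,
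\]
and the weight $\sigma(z)=1+\eps^{-1}\min(z,1-z)$. Define
\begin{gather*}
\Phi(v)=\sum_{|\gamma|\le\ell+1}\ \sup_{0\le t\le T,\,x}(1+t)^{J/2}|Z^\gamma f|,\qquad X(T)=\|\Phi\|_+,\\
Y(T)^2=\frac1\eps\int_0^1\sigma(z)\sup_{t\le T,\,y}[G]_{\ell,m}^2\dif z .
\end{gather*}
The quantity $X$ measures decay in time. The quantity $Y$ expresses that $G$ is concentrated near the faces.

\begin{proposition}\label{pro}
There is $\eta\in(0,a/4]$, independent of $\eps$ and $T$, with the following property. If $\delta\le\eta$ and a solution satisfies $X(T)+Y(T)\le\eta$, then $X(T)+Y(T)\le C\delta$, and for $j=0,\dots,J$,
\begin{align}\label{tiers}
\sup_{0\le t\le T}(1+t)^jE_{s-5j}+\int_0^T(1+t)^j\big(D_{s-5j}+E_{s-5j-5}\big)\dif t\le C\delta^2 .
\end{align}
\end{proposition}

Throughout this section we assume the hypotheses of the proposition, with $\eta$ small, and put $\lambda(t)=\eta(1+t)^{-J/2}$. Since $J\ge3$, we have $\int_0^\infty\lambda\dif t\le2\eta$. From $\cF_3(w)=\cF_3(0)+\int v_3\psi f\dif v$ we obtain
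\begin{align}\label{low}
e_{\ell+1}+[G]_{\ell+1,m}\le C\lambda .
\end{align}
In particular $|w|\le a/2$, so $M/m\ge ce^{a|v|^2/2}$ and, for each fixed $q$,
\begin{align}\label{weights}
\|\jv^qg\|_M\le C\|g\|,\qquad \|\jv^qM\|\le C .
\end{align}
We shall often use the following counting rule. In a product of derivatives of total order at most $s+1=2\ell+1$, all factors but one have order at most $\ell$, and these are bounded by \eqref{low}.

The conservation laws $\sum_{i=0}^3\partial_i\int v_i\psi F\dif v=0$ and \eqref{dec} give
\begin{align}\label{cons}
\sum_{i=0}^3A_i(w)\partial_iw=-\sum_{i=0}^2\int v_i\psi\,\partial_iG\dif v .
\end{align}
No normal derivative of $G$ occurs here. Solving for $\partial_zw$ and using the counting rule, we find
\begin{align}\label{normal}
|\nabla_{t,x}Z^\alpha w|\le Ce_{|\alpha|+1},\qquad|\alpha|\le s-1 .
\end{align}

We prove Proposition \ref{pro} in a series of lemmas. For $|\alpha|\le s$ set
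\[
G^\alpha=Z^\alpha G,\qquad h^\alpha=M\psi\cdot Z^\alpha w+G^\alpha,\qquad R^\alpha=Z^\alpha f-h^\alpha .
\]
Since $\int v_3\psi G^\alpha\dif v=0$, the inequalities \eqref{coer} and \eqref{coer2} apply to $G^\alpha$. Moreover $A_3(w)Z^\alpha w=\int v_3\psi h^\alpha\dif v$, so that
\begin{align}\label{wh}
|Z^\alpha w|^2\le C\|h^\alpha\|_M^2,\qquad |Z^\alpha w|^2\le C\int|v_3|\frac{(h^\alpha)^2}M\dif v .
\end{align}

\begin{lemma}\label{le1}
For $|\alpha|\le n\le s$ we have
\begin{align}\label{h}
\cT h^\alpha+\frac1\eps L_MG^\alpha=\frac1\eps S^\alpha-\cT R^\alpha,
\end{align}
where $\int\psi S^\alpha\dif v=0$ and, for $N\in\{M,m\}$,
\begin{gather}
\|S^\alpha\|_{N,-}\le C\eta[G]_{n,N}+C[G]_{\ell,N}[w]_n,\label{S}\\
\|R^\alpha\|_+\le C\lambda[w]_n,\qquad\|\cT R^\alpha\|\le C\lambda e_n .\label{R}
\end{gather}
\end{lemma}

\begin{proof}
Because $Q(M,M)=0$, we have $Q(F,F)=2Q(M,G)+Q(G,G)$. Applying $Z^\alpha$ to \eqref{B} gives \eqref{h} with
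\[
S^\alpha=2\sum_{0<\beta\le\alpha}\binom\alpha\beta Q(Z^\beta M,G^{\alpha-\beta})+\sum_{\beta\le\alpha}\binom\alpha\beta Q(G^\beta,G^{\alpha-\beta}).
\]
We estimate each term by \eqref{Q}. In the first sum, $\|Z^\beta M\|_{N,+}\le C[w]_{|\beta|}$. This is at most $C\eta$ if $|\beta|\le\ell$, and otherwise $|\alpha-\beta|\le\ell$. In the second sum one factor has order at most $\ell$ and is bounded by $C\eta$. This proves \eqref{S}.

For $\alpha\ne0$, $R^\alpha$ is a linear combination of terms $M\prod_{i=1}^k\psi\cdot Z^{\beta_i}w$ with $k\ge2$, $\beta_i\neq0$ and $\sum\beta_i=\alpha$. Hence every term of $\cT R^\alpha$ contains at least two derivatives of $w$ as factors. Each has order at most $|\alpha|$, the total order is $|\alpha|+1$, and at most one derivative is normal. Now \eqref{R} follows from \eqref{weights}, \eqref{normal} and the counting rule. For $\alpha=0$ we use $R^0=M-\mu-M\psi\cdot w$ and $\cT R^0=-M(\psi\cdot w)(\psi\cdot\cT w)$.
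\end{proof}

For $n\le s$ and $0\le j\le J$, let $\omega=(1+t)^j$ and
\begin{gather*}
\cE_{n,j}=\sup_{0\le t\le T}\omega E_n,\qquad\cD_{n,j}=\int_0^T\omega D_n\dif t,\qquad\cI_{n,j}=\int_0^T\omega E_n\dif t,\\
B(z)=\sum_{|\alpha|\le n}\inty\omega\int|v_3|\frac{(h^\alpha)^2}M\dif v\dif y\dif t,\qquad\cB_{n,j}=\sup_{0\le z\le1}\frac{B(z)}{\sigma(z)} .
\end{gather*}
We put $\cI_{n,-1}=0$. When $n$ and $j$ are fixed we drop them from $\cE,\cD,\cB$ and write
\[
\cR=\delta^2+\cI_{n,j-1}+\eta(\cE+\cD+\cB).
\]
By \eqref{wh}, at every height $z$,
\begin{align}\label{wtrace}
\inty\omega[w]_n^2\dif y\dif t\le CB(z)\le C\sigma(z)\cB .
\end{align}
The growth of $\sigma$ in \eqref{wtrace} is exactly what $Y$ can compensate:
\[
\frac1\eps\intx\omega[G]_{\ell,m}^2[w]_n^2\dif x\dif t\le CY(T)^2\cB .
\]
Together with \eqref{S} and \eqref{weights} this gives
\begin{align}\label{Sint}
\frac1\eps\sum_{|\alpha|\le n}\intx\omega\|S^\alpha\|_{M,-}^2\dif x\dif t\le C\eta^2(\cD+\cB)\le C\cR .
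\end{align}
On $\Sigma_-$ we have $h^\alpha=Z^\alpha b-R^\alpha$. By \eqref{R} and \eqref{wtrace} at $z=0,1$, the incoming flux $\mathfrak b(t)=\sum_{|\alpha|\le n}\int_{\Sigma_-}|v_3|(h^\alpha)^2m^{-1}\dif v\dif y$ satisfies
\begin{align}\label{in}
\int_0^T\omega\,\mathfrak b\dif t\le C\delta^2+C\eta^2\cB .
\end{align}

\begin{lemma}\label{le2}
We have
\begin{align}\label{en1}
\sup_{0\le t\le T}\omega\sum_{|\alpha|\le n}\int_\Omega\|h^\alpha\|_M^2\dif x+\cD+\cB\le C\cR .
\end{align}
\end{lemma}

\begin{proof}
Multiplying \eqref{h} by $2\omega h^\alpha/M$, we get
\begin{align}\label{id}
\cT\Big(\omega\frac{(h^\alpha)^2}M\Big)=\frac{2\omega h^\alpha}{\eps M}\big(S^\alpha-L_MG^\alpha\big)+r^\alpha,
\end{align}
where
\[
r^\alpha=\frac{(h^\alpha)^2}M(\omega'-\omega\,\psi\cdot\cT w)-\frac{2\omega h^\alpha}M\cT R^\alpha .
\]
By \eqref{low} and \eqref{normal}, $|\psi\cdot\cT w|\le C\lambda\jv^3$. So \eqref{weights} and \eqref{R} give $\int|r^\alpha|\dif v\le C(\omega'+\lambda\omega)e_n^2$, and the integral of $|r^\alpha|$ over $(0,T)\times\Omega\times\R^3$ is at most $C\cR$.

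First we integrate \eqref{id} over $(0,t)\times\Omega\times\R^3$. The function $h^\alpha-G^\alpha$ lies in the kernel of $L_M$, and is therefore orthogonal to $S^\alpha$ and to $L_MG^\alpha$. By \eqref{coer},
\[
\langle S^\alpha-L_MG^\alpha,h^\alpha\rangle_M=\langle S^\alpha-L_MG^\alpha,G^\alpha\rangle_M\le-\frac{c_0}2\|G^\alpha\|_{M,+}^2+C\|S^\alpha\|_{M,-}^2 .
\]
The outgoing boundary term has a good sign, and the incoming one is bounded by \eqref{in}. Using \eqref{Sint}, we obtain
\begin{align}\label{en0}
\sup_{0\le t\le T}\omega\sum_{|\alpha|\le n}\int_\Omega\|h^\alpha\|_M^2\dif x+\cD+B(0)+B(1)\le C\cR .
\end{align}

Second, let $z\le1/2$. We multiply \eqref{id} by $\operatorname{sgn}v_3$ and integrate over $(0,T)\times\TT\times(0,z)\times\R^3$. The terms at time $T$ and at height $0$ are bounded by \eqref{en0}. Hence
\[
B(z)\le C\cR+\frac C\eps\sum_{|\alpha|\le n}\int_0^z\!\!\inty\omega\|h^\alpha\|_{M,+}\big(\|G^\alpha\|_{M,+}+\|S^\alpha\|_{M,-}\big)\dif y\dif t\dif z' .
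\]
Here $\|h^\alpha\|_{M,+}\le C[w]_n+\|G^\alpha\|_{M,+}$. The Cauchy--Schwarz inequality, \eqref{wtrace}, \eqref{Sint} and \eqref{en0} yield
\[
B(z)\le C\cR+C\cR^{1/2}\Big(\frac{\cB}\eps\int_0^z\sigma\dif z'\Big)^{1/2}\le C\cR+C\sigma(z)(\cR\cB)^{1/2}.
\]
For $z\ge1/2$ we integrate over $(z,1)$ instead. Thus $\cB\le C\cR+C(\cR\cB)^{1/2}$, which gives $\cB\le C\cR$.
\end{proof}

Next we pass from the weight $1/M$ to the stronger weight $1/m$.

\begin{lemma}\label{le3}
We have
\begin{gather}
\cE_{n,j}+\cD_{n,j}+\cB_{n,j}\le C(\delta^2+\cI_{n,j-1}),\label{en2}\\
\cI_{n,j}\le C\intx\omega[w]_n^2\dif x\dif t+C(\delta^2+\cI_{n,j-1}).\label{en3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal W(t)=\sum_{|\alpha|\le n}\int_\Omega\|h^\alpha\|^2\dif x$. By \eqref{weights} and \eqref{wh}, $\mathcal W$ is comparable to $E_n$. We multiply \eqref{h} by $2h^\alpha/m$ and integrate in $(x,v)$. From \eqref{Q}, \eqref{coer2}, \eqref{low} and \eqref{S},
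\[
\langle L_MG^\alpha,h^\alpha\rangle\ge\frac{c_0}4\|G^\alpha\|_+^2-C|Z^\alpha w|^2,\qquad
|\langle S^\alpha,h^\alpha\rangle|\le C\eta\big([G]_{n,m}^2+[w]_n^2\big).
\]
Also $|\langle\cT R^\alpha,h^\alpha\rangle|\le C\eta e_n^2$. Since $\eps\le1$ and $\eta$ is small,
\[
\mathcal W'+\frac{2c}\eps\mathcal W\le\frac C\eps\int_\Omega[w]_n^2\dif x+\mathfrak b .
\]
For $0\le t'\le t$ we have $\omega(t)\le C\omega(t')e^{c(t-t')/\eps}$. Therefore
\begin{align}\label{duh}
\omega(t)E_n(t)\le C\int_0^te^{-c(t-t')/\eps}\,\omega(t')\Big(\frac1\eps\int_\Omega[w]_n^2\dif x+\mathfrak b\Big)(t')\dif t' .
\end{align}
By \eqref{wh}, \eqref{in} and \eqref{en1}, this gives $\cE\le C\cR$. So $\cE+\cD+\cB\le C\cR$, and \eqref{en2} follows for small $\eta$. Integrating \eqref{duh} in $t$, and using \eqref{in} and \eqref{en2}, we get \eqref{en3}.
\end{proof}

The following lemma converts the dissipation at the faces into decay in the interior.

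\begin{lemma}\label{le4}
For $5\le n\le s$ we have $\cI_{n-5,j}\le C(\delta^2+\cI_{n,j-1})$.
\end{lemma}

\begin{proof}
We first claim that, for every complex $5\times5$ matrix $\Lambda$, a solution of $V'=\Lambda V+\varphi$ on $(0,1)$ satisfies
\begin{align}\label{ode}
\sup|V|\le C(1+|\Lambda|)^4\big(|V(0)|+|V(1)|+\|\varphi\|_{L^1(0,1)}\big).
\end{align}
After a unitary change of basis, $\Lambda$ is upper triangular. Integrate the $i$-th equation from $0$ if $\operatorname{Re}\Lambda_{ii}\le0$, and from $1$ otherwise. This gives
\[
\sup|V_i|\le|V_i(0)|+|V_i(1)|+\|\varphi_i\|_{L^1}+|\Lambda|\sum_{k>i}\sup|V_k|,
\]
and \eqref{ode} follows by downward induction on $i$.

Now write \eqref{cons} as $\sum_{i=0}^3A_i(0)\partial_iw=r$, with
\[
r=-\sum_{i=0}^2\int v_i\psi\,\partial_iG\dif v-\sum_{i=0}^3\big(A_i(w)-A_i(0)\big)\partial_iw .
\]
By \eqref{normal} and the counting rule, $|Z^\alpha r|\le C[G]_{n,M}+C\lambda e_n$ for $|\alpha|\le n-1$.

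Fix a smooth function $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,\infty)$. For $t\ge0$ let $\phi(t)=\chi(t-T)\omega(t)^{1/2}$. Its derivatives satisfy
\[
|\phi^{(k)}|^2\le Cj(1+t)^{j-1}+C\omega\mathbf 1_{[T-1,T]}\le C\omega,\qquad 1\le k\le s.
\]
The function $V=\phi w$, extended by zero to all $t\in\R$, solves
\[
\sum_{i=0}^3A_i(0)\partial_iV=\tilde r:=\phi r+\phi'A_0(0)w .
\]
Write $H^k=H^k(\R\times\TT)$. The bounds on $r$ and $\phi$, together with \eqref{wtrace}, give
\[
\int_0^1\|\tilde r\|_{H^{n-1}}^2\dif z+\sum_{z=0,1}\|V(z)\|_{H^{n-1}}^2\le C\big(\cE+\cD+\cB+\cI_{n,j-1}\big).
\]
We take the Fourier transform in $(t,y)$, with dual variable $\zeta$. As $A_3(0)$ is invertible, we can apply \eqref{ode} with $|\Lambda|\le C|\zeta|$. By Plancherel's theorem and \eqref{en2},
\[
\int_0^1\|V\|_{H^{n-5}}^2\dif z\le C(\delta^2+\cI_{n,j-1}).
\]
This bounds the integral of $\omega[w]_{n-5}^2$ over $0\le t\le T-1$. The integral over the remaining times is at most $C\cE$. The lemma now follows from \eqref{en2} and from \eqref{en3} at order $n-5$.
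\end{proof}

We apply \eqref{en2} and Lemma \ref{le4} with $n=s-5j$, successively for $j=0,\dots,J$. The term $\cI_{s-5j,j-1}$ vanishes for $j=0$, and for $j\ge1$ it was bounded in the preceding step. Hence
\begin{align}\label{all}
\cE_{s-5j,j}+\cD_{s-5j,j}+\cB_{s-5j,j}+\cI_{s-5j-5,j}\le C\delta^2,\qquad0\le j\le J,
\end{align}
which contains \eqref{tiers}.

It remains to estimate $X$ and $Y$. Let $p=\ell+3$, so that $s-5J=p+6$ and $s-5J-5=p+1$. The embedding $H^1(0,1;H^2(\TT))\subset L^\infty(\Omega)$ and \eqref{normal} give
\begin{align}\label{wsup}
\sup_x[w]_p\le CE_{p+3}^{1/2}\le C\delta(1+t)^{-J/2}.
\end{align}
For $|\gamma|\le p$ we rewrite \eqref{h} as
\begin{align}\label{G}
\cT G^\gamma+\frac1\eps L_MG^\gamma=\frac1\eps S^\gamma-\cT Z^\gamma M .
\end{align}
By \eqref{S}, \eqref{wsup}, $\delta\le\eta$ and \eqref{normal}, for $N\in\{M,m\}$,
\begin{align}\label{Glow}
\|S^\gamma\|_{N,-}\le C\eta[G]_{p,N},\qquad\|\cT Z^\gamma M\|\le Ce_{p+1}.
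\end{align}

\begin{lemma}\label{le5}
We have $Y(T)\le C\delta$.
\end{lemma}

\begin{proof}
Let $\tilde\sigma=\sigma+4/c_0$. We multiply \eqref{G} by $2\tilde\sigma G^\gamma/m$, integrate, and sum over $|\gamma|\le p$. By \eqref{coer2}, the collision term contributes at least $c_0\eps^{-1}\tilde\sigma\|G^\gamma\|_+^2$ to the integrand. The term produced by $v_3\partial_z\tilde\sigma$ is at most $\eps^{-1}\|G^\gamma\|_+^2$, which is at most a quarter of this. The term with $S^\gamma$ is absorbed by \eqref{Glow}. On $\Sigma_-$ we have $G^\gamma=Z^\gamma b-Z^\gamma(M-\mu)$, so the incoming term is at most $C(\delta^2+\cB_{p,0})$. Young's inequality now gives
\[
\frac1\eps\intx\sigma[G]_{p,m}^2\dif x\dif t\le C(\delta^2+\cB_{p,0})+C\intx\eps\tilde\sigma\,e_{p+1}^2\dif x\dif t .
\]
Since $\eps\tilde\sigma\le C$, the right-hand side is at most $C\delta^2$ by \eqref{all}. For each $z$ we finally apply the embedding $H^2\subset L^\infty$ for $\cH_+$-valued functions on $(-\infty,T)\times\TT$. Its constant does not depend on $T$.
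\end{proof}

\begin{lemma}\label{le6}
We have $X(T)\le C\delta$.
\end{lemma}

\begin{proof}
We first consider the velocities in $O_k=\{|v|\le k,\ |v_3|\ge1/k\}$. Solving \eqref{G} for $\partial_zG^\gamma$ and using \eqref{Glow}, we find
\[
\|G^\gamma\|_{L^2(O_k)}+\|\eps\partial_zG^\gamma\|_{L^2(O_k)}\le C_k\big([G]_{p,M}+\eps e_{p+1}\big),\qquad|\gamma|\le p .
\]
A function $g(z)$ with values in a Hilbert space satisfies
\[
\sup_z|g|^2\le\frac2\eps\int_0^1\big(|g|^2+|\eps g'|^2\big)\dif z.
\]
We use this for each $v$, in the space $L^2((1+t)^J\dif y\dif t)$. Then \eqref{all} gives
\[
\int_{O_k}\sup_z\inty(1+t)^J|G^\gamma|^2\dif y\dif t\dif v\le C_k(\cD_{p,J}+\cI_{p+1,J})\le C_k\delta^2 .
\]
Sobolev's inequality in $(t,y)$ costs two derivatives, and $p-2=\ell+1$. The part $M-\mu$ of $f$ is bounded by \eqref{wsup}. Hence
\begin{align}\label{compact}
\|\mathbf 1_{O_k}\Phi\|\le C_k\delta .
\end{align}

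Next we apply $Z^\gamma$, $|\gamma|\le\ell+1$, to \eqref{f} and integrate along characteristics. For $0\le t'\le t$ we have $(1+t)^{J/2}\le C_0(1+t')^{J/2}e^{\nu(t-t')/(2\eps)}$. With \eqref{Q} and \eqref{bsup} this gives
\[
\|\Phi\|_+\le C\delta+C_0\|(K^++K^-)\Phi\|+(C_0a+C\eta)\|\Phi\|_+ .
\]
The last term is absorbed. Since $K^\pm$ are compact, the operator norm of $(K^++K^-)(1-\mathbf 1_{O_k})$ on $\cH$ tends to zero as $k\to\infty$. For a large fixed $k$ we therefore get $\|\Phi\|_+\le C\delta+C\|\mathbf 1_{O_k}\Phi\|$, and \eqref{compact} completes the proof.
\end{proof}

Proposition \ref{pro} follows from \eqref{all} and Lemmas \ref{le5} and \ref{le6}.

\section{Proof of the main theorems}

\noindent\textbf{Proof of Theorem \ref{th1}.}
Choose $\delta_0\le\eta$ so small that Theorem \ref{loc} applies and that $C\delta_0\le\eta/2$ in Proposition \ref{pro}. We have $X(0)=Y(0)=0$. By the regularity in Theorem \ref{loc}, $X$ is continuous in $T$, and so is $Y$ as long as $X$ is small. Whenever $X+Y\le\eta$, Proposition \ref{pro} improves this to $X+Y\le\eta/2$, and Theorem \ref{loc} extends the solution by the time $\tau\eps$. Hence the solution is global and the conclusions of the proposition hold for all $T$. They give \eqref{main1}, and together with \eqref{normal} they give \eqref{main2}. Uniqueness and positivity are part of Theorem \ref{loc}. \qed

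\medskip
For the limit we need to know that the boundary conditions \eqref{EBC} are dissipative. The exponential weight in the next proof is borrowed from the half-space theory \cite{UYY}. We decrease $\delta_0$ if necessary, so that all bounds of the form $C\delta$ below are at most $a$.

For fixed $(t,y)$, the function $H^\eps(\xi)=F^\eps(t,y,\eps\xi)$, $0\le\xi\le1/\eps$, solves
\begin{align}\label{resc}
v_3\partial_\xi H^\eps=Q(H^\eps,H^\eps)+\varrho,\qquad\varrho=-\eps\sum_{i=0}^2v_i\partial_iF^\eps,
\end{align}
and $\|\varrho\|_-\le C\eps\delta(1+t)^{-J/2}$ by \eqref{main2}.

\begin{lemma}\label{le7}
Let $W\in\mathcal C_+(b(t,y))$, with layer $H$. Put $U=w^\eps(t,y,0)-W$ and $\Theta=\delta(1+t)^{-J/2}+\sup_\xi\|H-\mu\|_+$. Then
\[
A_3(w^\eps(t,y,0))\,U\cdot U\le C\eps\Theta^2 .
\]
The same holds at $z=1$, with $\mathcal C_-$ and $-A_3$ in place of $\mathcal C_+$ and $A_3$.
\end{lemma}

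\begin{proof}
The difference $h=H^\eps-H$ satisfies $\|h\|_+\le C\Theta$ and
\begin{align}\label{diff}
v_3\partial_\xi h+L_mh=Q(H^\eps+H-2m,h)+\varrho,\qquad h(0,v)=0\quad\text{for }v_3>0,
\end{align}
where $\|H^\eps+H-2m\|_+\le C_0a$. Let $A=\int v_3\,\psi\otimes\psi\,m\dif v$. Write $h=m\psi\cdot\kappa+g$, where $A\kappa=\int v_3\psi h\dif v$. Then $\int v_3\psi g\dif v=0$, and therefore
\[
\langle v_3h,h\rangle=A\kappa\cdot\kappa+\langle v_3g,g\rangle\ge A\kappa\cdot\kappa-\|g\|_+^2,\qquad\langle L_mh,h\rangle\ge c_0\|g\|_+^2 .
\]
Let $\kappa_0=\kappa(0)$. The moments of \eqref{diff} give $A\kappa'=\int\psi\varrho\dif v$, so $|\kappa(\xi)-\kappa_0|\le C\eps\xi\Theta$. The boundary condition and the Cauchy--Schwarz inequality give
\[
-\langle v_3h,h\rangle(0)=\int|v_3|\frac{h(0)^2}m\dif v\ge c_1|\kappa_0|^2,
\]
with $c_1>0$ independent of $a$.

We multiply \eqref{diff} by $2e^{-c_0\xi}h/m$ and integrate over $0<\xi<1/\eps$ and $v\in\R^3$. The terms involving $\varrho$, $\kappa-\kappa_0$ or $e^{-c_0/\eps}$ are bounded by $C\eps\Theta^2$. We obtain
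\begin{multline*}
c_1|\kappa_0|^2+A\kappa_0\cdot\kappa_0+c_0\int_0^{1/\eps}e^{-c_0\xi}\|g\|_+^2\dif\xi\\
\le C_0a\int_0^{1/\eps}e^{-c_0\xi}\big(|\kappa_0|^2+\|g\|_+^2\big)\dif\xi+C\eps\Theta^2 .
\end{multline*}
Hence $A\kappa_0\cdot\kappa_0\le-\frac{c_1}2|\kappa_0|^2+C\eps\Theta^2$.

By \eqref{layer}, the flux $\int v_3\psi H\dif v$ is constant and equal to $\cF_3(W)$. Thus $A\kappa_0=\cF_3(w^\eps)-\cF_3(W)$ at $z=0$. Since $|A_3(w')-A|\le C_0a$ for $|w'|\le a$, we have $|\kappa_0-U|\le C_0a|U|$. Consequently
\[
A_3(w^\eps)U\cdot U\le A\kappa_0\cdot\kappa_0+C_0a|\kappa_0|^2\le C\eps\Theta^2 .
\]
At $z=1$ we use $\xi=(1-z)/\eps$, which changes the sign of $v_3\partial_\xi$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th2}.}

Step 1: The Euler equations. By \eqref{main2}, $w^\eps$ converges locally uniformly on $[0,\infty)\times\bar\Omega$, along a sequence $\eps\to0$, to a Lipschitz function $w$ with $w|_{t=0}=0$. The bound $Y\le C\delta$ gives
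\begin{align}\label{Gsmall}
\int_0^1\|G^\eps(t,y,z)\|_+^2\dif z\le C\delta^2\eps\qquad\text{for all }(t,y).
\end{align}
We can therefore pass to the limit in the conservation laws, and $w$ solves \eqref{E}. The bounds $|Z^\gamma w|\le C\delta(1+t)^{-J/2}$, $|\gamma|\le\ell+1$, are inherited from \eqref{main2}. Since $\partial_zw=-A_3(w)^{-1}\sum_{i\le2}A_i(w)\partial_iw$, induction on the number of normal derivatives extends them to all derivatives of order at most $\ell+1$.

Step 2: The boundary conditions. Fix $(t,y)$. The functions $H^\eps(\xi)$ are bounded in $\cH_+$. By \eqref{resc}, the functions $\xi\mapsto\int H^\eps\varphi\dif v$ are uniformly Lipschitz for each $\varphi\in C_c(\{v_3\ne0\})$. Along a further subsequence, $H^\eps(\xi)$ thus converges weakly in $\cH_+$ for every $\xi\ge0$. The limit $H$ is weakly continuous, equals $\mu+b(t,y)$ for $\xi=0$ and $v_3>0$, and satisfies
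\begin{align}\label{Hdecay}
\sup_\xi\|H-\mu\|_+\le C\delta(1+t)^{-J/2}.
\end{align}
For bounded $\varphi$ we have
\[
\int Q(H^\eps,H^\eps)\varphi\dif v=\iint H^\eps(v)H^\eps(v_*)\Psi(v,v_*)\dif v\dif v_*,
\]
where $\Psi$ depends only on $\varphi$ and $|\Psi|\le C|v-v_*|\sup|\varphi|$. For each $\xi$, the product $H^\eps\otimes H^\eps$ converges weakly to $H\otimes H$ in $\cH\otimes\cH$. By dominated convergence in $\xi$ we can pass to the limit in \eqref{resc}, and we get $v_3\partial_\xi H=Q(H,H)$.

Moreover, $G^\eps(t,y,\eps\xi)$ converges weakly to $H(\xi)-M[w(t,y,0)]$. Fatou's lemma and \eqref{Gsmall} give the last condition in \eqref{layer}. Hence $w(t,y,0)\in\mathcal C_+(b(t,y))$. The face $z=1$ is treated in the same way.

Step 3: Rate and uniqueness. Let $\tilde w$ be any Lipschitz solution of \eqref{E}, \eqref{EBC} with $|\tilde w|\le a$. For arbitrary $\eps\in(0,1]$ put $U=w^\eps-\tilde w$. By \eqref{cons},
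\[
\sum_{i=0}^3A_i(w^\eps)\partial_iU=-\sum_{i=0}^3\big(A_i(w^\eps)-A_i(\tilde w)\big)\partial_i\tilde w-\sum_{i=0}^2\int v_i\psi\,\partial_iG^\eps\dif v .
\]
Let $\mathcal U(t)=\int_\Omega A_0(w^\eps)U\cdot U\dif x$, so that $\mathcal U(0)=0$. We multiply by $2U$, integrate over $\Omega$, and bound the boundary terms by Lemma \ref{le7}. This gives
\begin{align}\label{gron}
\mathcal U'\le C\sup_x\big(|\nabla_{t,x}w^\eps|+|\nabla_{t,x}\tilde w|\big)\,\mathcal U+C(\eps D_1)^{1/2}\mathcal U^{1/2}+C\eps\sup_{\partial\Omega}\Theta^2 .
\end{align}
By \eqref{tiers} with $j=J$ and the Cauchy--Schwarz inequality, $\int_0^\infty D_1^{1/2}\dif t\le C\delta$.

For $\tilde w=w$, both the coefficient of $\mathcal U$ and $\Theta$ are at most $C\delta(1+t)^{-J/2}$, by \eqref{main2}, Step 1 and \eqref{Hdecay}. Gronwall's inequality gives $\sup_{t\ge0}\mathcal U\le C\delta^2\eps$. Together with \eqref{Gsmall} this proves \eqref{rate}.

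For a general $\tilde w$ on $[0,T]$ we still have $\Theta\le2a$. Then \eqref{gron} shows that $w^\eps\to\tilde w$ in $L^2(\Omega)$ for $t\le T$. Hence $\tilde w=w$.

Step 4: Sharpness. By Step 3, the whole family $w^\eps$ converges to $w$, so Step 2 applies along every sequence $\eps\to0$. Let $(t,y)$ be such that $\mu+b(t,y)$ does not agree with a Maxwellian on $\{v_3>0\}$. Choose a sequence along which
\[
I_\eps(y)=\int_0^1\|H^\eps(\xi)-M[w(t,y,\eps\xi)]\|_+^2\dif\xi
\]
tends to its lower limit, and let $H$ be a layer obtained from it. Then
\[
\liminf_{\eps\to0}I_\eps(y)\ge\int_0^1\|H(\xi)-M[w(t,y,0)]\|_+^2\dif\xi>0,
\]
because $H$ is weakly continuous and $H(0)$ is not a Maxwellian. Finally,
\[
\frac1\eps\int_\Omega\|F^\eps-M[w]\|_+^2\dif x\ge\int_{\TT}I_\eps(y)\dif y,
\]
and Fatou's lemma completes the proof. \qed

\end{document}
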